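\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{ithm}{Theorem}[section]
\newtheorem{iconj}[ithm]{Conjecture}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\brho}{\boldsymbol{\rho}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\eps}{\epsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\Sh}{\mathrm{Sh}}
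\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[Semisimplicity for Shimura Varieties]{Semisimplicity of the Cohomology of Shimura Varieties of Types $A$ and $C$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Galois action on the $\ell$-adic intersection cohomology of a Shimura variety of type $A$ or $C$ is semisimple, for every level, every coefficient system and every prime $\ell$. This includes all Siegel and all unitary Shimura varieties. The proof applies the Eichler-Shimura relation in Taylor-Wiles families, and removes the remaining extension classes by level raising.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
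Let $f$ be a newform with Galois representation $\rho_f$. By the Eichler-Shimura relation, each Galois element $g$ satisfies the characteristic polynomial of $\rho_f(g)$ on the $f$-part of the cohomology of a modular curve. Boston, Lenstra and Ribet \cite{BLR} showed that this forces the $f$-part to be a direct sum of copies of $\rho_f$. For Shimura varieties of Hodge type, the congruence relation was proved by Lee \cite{Lee20} under a condition on the Newton strata, and in general in \cite{Wu,DvHKZ}. This paper concerns the corresponding statement about the Galois action.

Let $(G,X)$ be a Shimura datum with reflex field $E$, and let $K$ be a neat level. Let $\cL_\xi$ be the $\ell$-adic sheaf on $\Sh_K$ attached to an irreducible algebraic representation $\xi$ of $G$. The semisimplicity conjecture of Grothendieck and Serre predicts the following for the minimal compactification.

\begin{iconj}\label{conj}
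The representation of $\mathrm{Gal}(\overline{\Q}/E)$ on $IH^i(\Sh^{\min}_{K,\overline{\Q}},\cL_\xi)$ is semisimple.
\end{iconj}

We say that $(G,X)$ is \emph{of type $A$ or $C$} if each simple factor of $G^{\mathrm{ad}}$ has one of these two types. This covers the Siegel, Hilbert-Siegel and quaternionic Shimura varieties, and the unitary Shimura varieties of all signatures, compact or not.

\begin{ithm}\label{main}
If $(G,X)$ is of type $A$ or $C$, then Conjecture \ref{conj} holds for all $K$, $\xi$, $i$ and $\ell$.
\end{ithm}

No condition is imposed on the automorphic representations that contribute: they may be endoscopic, non-tempered or of CM type. We also obtain the Grothendieck-Serre conjecture in its original form for a class of smooth projective varieties.

\begin{ithm}\label{toroidal}
Let $\overline Y$ be a smooth projective toroidal compactification of a mixed Shimura variety whose pure part is of type $A$ or $C$, for example of a power of the universal abelian scheme over a Siegel modular variety. Then $H^i(\overline Y_{\overline\Q},\Q_\ell)$ is a semisimple Galois representation for all $i$ and $\ell$.
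\end{ithm}

We do not treat the types $B$, $D$, $E$, and we make no claim about the semisimplicity of an individual Frobenius element. We use the endoscopic classification \cite{Art,Mok,KMSW} and the weak transfer of \cite{Shin}. Their outstanding hypotheses are supplied by the preprints \cite{AGIKMS,HD}.

\subsection*{Previously known results}
For $H^1$ with constant coefficients, semisimplicity is a theorem of Faltings \cite{Fal}. Nekov\'a\v{r} \cite{Nek} proved it for quaternionic Shimura varieties, using congruence relations for partial Frobenii. Fayad and Nekov\'a\v{r} \cite{FN} treated certain isotypic components for unitary groups. Lee \cite{Lee22} extended their method to abelian type. Her theorem assumes that the Langlands parameter exists, and that the expected tensor factors of the cohomology are strongly irreducible with distinct Hodge-Tate weights. Both of these conditions can fail for Siegel varieties.

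\subsection*{Method of proof}
A Hecke eigenspace $W$ in interior cohomology has an associated Galois representation $\rho$, corresponding to the standard representation of the dual group. Let $U$ be the unipotent radical of the algebraic monodromy group of $W$. Our first result, stated precisely as Theorem \ref{structure}, limits the extensions that can occur in $W$.

\begin{ithm}\label{introstructure}
On an open subgroup of the Galois group, each constituent of $U^{\mathrm{ab}}$ lies in a representation $\rho'\otimes\rho''^\vee\otimes\chi$ with no Hodge-Tate weight $0$. Here $\rho',\rho''$ are constituents of $\rho\oplus1$ and $\chi$ is a character.
\end{ithm}

The congruence relation says little when the monodromy of $\rho$ is small. We therefore deform $W$ at many Taylor-Wiles primes, whose inertia groups enlarge the monodromy. The cohomology need not be flat in this deformation. However, the flat locus is cut out by a number of equations that does not depend on the number of primes, and this is enough.

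It remains to show that the resulting Selmer groups vanish. Call a compatible system with distinct Hodge-Tate weights \emph{neat} if, at a density one set of primes, no ratio of two Frobenius eigenvalues is a root of unity. This can be arranged by a CM base change (Lemma \ref{neat}). Let $\eps$ be the cyclotomic character.

\begin{ithm}\label{selmer}
Let $F$ be an imaginary CM field, Galois over $\Q$. Let $\rho_1,\rho_2$ be the $\ell$-adic representations of two regular algebraic cuspidal representations of general linear groups over $F$. Assume that they are neat, and that $\rho_a^c\simeq\rho_a^\vee\otimes\eps^{-w}$ for one integer $w$ and $a=1,2$.
\begin{enumerate}
\item Each $\rho_a$ is irreducible.
\item If $\rho_1\otimes\rho_2^\vee$ has no Hodge-Tate weight $0$, then $H^1_g(F,\rho_1\otimes\rho_2^\vee)=0$.
\end{enumerate}
\end{ithm}

Here $H^1_g$ classifies de Rham extensions. Part (1) is proved in \cite{PT} for a positive density of $\ell$. Adjoint Selmer groups of irreducible representations are treated in \cite{NT,Tho,AHTW}; part (2) is about the reducible representation $\rho_1\oplus\rho_2$.

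To prove Theorem \ref{selmer} we use a unitary Shimura variety that is indefinite at two real places, as in \cite{Car12}. Its cohomology carries two commuting Galois actions, in the spirit of the plectic conjecture of Nekov\'a\v{r} and Scholl. At a level raising prime there are then two monodromy operators. Comparing them produces a ramified Galois cohomology class, and these classes annihilate the dual Selmer group. The use of level raising and Mazur's principle to bound Selmer groups goes back to Ribet, Khare \cite{Kha} and Bertolini-Darmon.

Finally, the Hodge-Riemann relations allow us to pass from interior cohomology to compactifications.

\subsection*{Structure of article}
Section 2 constructs the families and states the congruence relation on them. Section 3 proves Theorem \ref{introstructure}. Section 4 studies the auxiliary unitary Shimura variety, and Section 5 proves Theorem \ref{selmer}. Theorems \ref{main} and \ref{toroidal} are deduced in Section 6.

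\section{Taylor-Wiles families}
Let $k$ be a finite extension of $\Q_\ell$, enlarged whenever necessary, with ring of integers $\cO$. Frobenius elements are geometric. Semisimplicity is unaffected by twisting and by passing to an open subgroup.

\subsection{Limits}
We take limits along an ultrafilter, as in \cite{Sch18,NT,Swe}. Fix a non-principal ultrafilter on the integers $m\geq1$. The words ``limit'' and ``almost all $m$'' refer to it. Let $L$ be a number field, Galois over $\Q$, and let $\Gamma$ be the ultrapower of $G_L$.

A representation of $\Gamma$ over a complete Noetherian local $\cO$-algebra is \emph{admissible} if its finite quotients are ultraproducts of continuous representations of $G_L$, unramified outside sets $S_m$ of bounded size. We use the same word after inverting $\ell$. Its Galois cohomology is defined by taking ultraproducts for the finite quotients, and then the inverse limit. Poitou-Tate duality and the Euler characteristic formula pass to the limit.

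An \emph{ultraprime} is a sequence of degree one primes of $L$ whose norms $q_m$ tend to infinity. By Chebotarev's theorem, any element of $\Gamma$ agrees with the Frobenius of an ultraprime on finitely many given admissible representations.

Similarly, given levels $K_m$ and inverse systems $(\cL_{m,j})_j$ of finite local systems, with each $\cL_{m,j}$ defined for almost all $m$, the \emph{limit cohomology} is
\[
\Big(\varprojlim_j\ \operatorname{ultraprod}_m H^i(\Sh_{K_m,\overline\Q},\cL_{m,j})\Big)[1/\ell].
\]
Sequences of operators with bounded denominators act on it. Long exact sequences pass to the limit, because ultraproducts are countably saturated.

\subsection{Construction of families}
Suppose that $L$ contains the reflex field and splits $G$. Let $\hat T\subset\hat G$ be a maximal torus, with Weyl group $\Omega$. Let $H^*_\fp\subset H^*(\Sh_{K,\overline\Q},\cL_\xi)$ be the generalized eigenspace for a system $\fp$ of unramified Hecke eigenvalues. A \emph{Taylor-Wiles datum} consists of
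\begin{itemize}
\item an ultraprime with $q_m\equiv1\bmod\ell^m$;
\item a standard Levi subgroup $M$, and a representative $t\in\hat T$ of the limit of the Satake parameters of $\fp$ at $q_m$, whose stabilizer in $\Omega$ lies in $\Omega_M$;
\item an element $\nu\in X^*(M)\otimes\Z_\ell=X_*(Z(\hat M))\otimes\Z_\ell$.
\end{itemize}
We replace $K_{q_m}$ by the parahoric subgroup of type $M$. We twist $\cL_\xi$ by the character obtained from $\nu$ and a surjection $\mathbb F_{q_m}^\times\to\Delta_m=\Z/\ell^m$, sending the generator of $\Delta_m$ to $1+s$. The positive elements of $M(\Q_{q_m})$ define a commutative algebra of \emph{$U$-operators}.

Several data give variables $s_1,\dots,s_b$. Put $A=\cO[[s_1/\ell^c,\dots,s_b/\ell^c]][1/\ell]$, the ring of bounded functions on a small polydisc. To \emph{shrink} is to increase $c$.

\begin{proposition}\label{family}
After shrinking, there is a complex $C$ of finite free $A$-modules whose fiber at $0$ is $H^*_\fp$ with zero differential, and which has the following property. After pullback to any polydisc or point, the cohomology of $C$ is a direct summand of the limit cohomology. This summand is stable under all operators commuting with the $U$-operators and the unramified Hecke operators.
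\end{proposition}

\begin{proof}
At $s=0$ the Iwahori-Hecke algebras at $q_m$ converge to $k[\hat T]\rtimes\Omega$. Let $e_G,e_M$ be the averaging idempotents of $\Omega,\Omega_M$. By the condition on $t$ and \'etale descent, there is $\delta\in k[\hat T]^{\Omega_M}$ with $\delta(t)\neq0$ such that
\[
e_MN[1/\delta]=e_GN\otimes_{k[\hat T]^\Omega}k[\hat T]^{\Omega_M}[1/\delta]
\]
for every module $N$. In particular, a power of $\delta e_M$ lies in the two-sided ideal generated by $e_G$. The product of these powers over all the data therefore factors through finitely many copies of the fixed complex of level $K$. So some polynomial $u$ in the $U$-operators and unramified Hecke operators is homotopic, at $s=0$, to an idempotent $u_0$ of finite rank with image $H^*_\fp$.

The limit of the cellular cochain complexes has terms $\mathbf C^i[[s_1,\dots,s_b]]$, with $\mathbf C^i$ torsion free and $\ell$-adically complete. Change $u$ by a homotopy so that $u(0)=u_0$. After shrinking, $u$ is close to $u_0$, and iterating $u\mapsto3u^2-2u^3$ converges to an idempotent chain map. Let $C$ be its image. The characteristic polynomial of $u|_C$, evaluated at $u$, kills $C$ and is invertible on the complement. This gives the last assertion.
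\end{proof}

\subsection{The congruence relation}
Let $V_\mu$ be the minuscule representation of $\hat G$ that defines the Hecke polynomial, and let $\Omega_\mu$ be the stabilizer of its highest weight.

\begin{proposition}\label{ES}
Let $(G,X)$ be of Hodge type, and let $w$ be an ultraprime away from the level. Then $k[\hat T]^{\Omega_\mu}$ acts on the limit cohomology, commuting with the Hecke operators away from $w$. The subring $k[\hat T]^\Omega$ acts by the spherical Hecke operators at $w$, and the highest weight acts by $q^{-\dim X/2}\Frob_w$. Each element acts with a denominator independent of $w$.
\end{proposition}

\begin{proof}
By \cite{DvHKZ}, the cohomology at infinite level at $q_m$ is the restriction to the trivial bundle of $T_{V_\mu}\mathcal F$, up to shift and twist. Here $\mathcal F$ is a complex on $\mathrm{Bun}_G$ and $T_{V_\mu}$ is the Hecke operator of \cite{FS}. The identification is equivariant for the Weil group and for $G(\mathbb A_f)$, and our coefficient systems come from the level away from $q_m$.

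The excursion construction (\cite{Laf}, \cite[Ch.~VIII--IX]{FS}), applied to Frobenius with one extra leg labelled $V_\mu$, gives an action of the algebra of equivariant morphisms $\hat G\to\End V_\mu$. Integral morphisms act integrally. The tautological morphism gives Frobenius, and scalar morphisms give the spherical Hecke operators, as in \cite{Kos,DvHKZ}. Restriction to $\hat T$ and to the highest weight line embeds this algebra in $k[\hat T]^{\Omega_\mu}$. Surjectivity can be checked in codimension one. Since $V_\mu$ is minuscule, this reduces to the standard representation of $\GL_2$, where it is clear.
\end{proof}

\section{The unipotent radical of the monodromy group}
\subsection{Galois representations}\label{setup}
In this section $(G,X)$ is of Hodge type and $G=G_1G_2$ is an almost direct product. The group $G_2$ is a central torus, and $G_1$ is the Weil restriction of an inner form of $\mathrm U_N$ or $\mathrm{Sp}_{N-1}$ over a totally real field. Each real place $v$ of that field gives a standard representation $\hat G\to\hat G_1\to\GL_N$. We take $L$ to be a CM field over which $G$ is an inner form of a split group. This suffices in Section 2, since $G$ is then split at almost all primes that split in $L$.

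\begin{lemma}\label{galois}
Let $\pi$ be a discrete automorphic representation of $G$ with the infinitesimal character of an algebraic representation. There is a representation $\rho=\bigoplus_v\rho^{(v)}$ of $G_L$ matching the standard Satake parameters of $\pi$, with the usual twist in the unitary case. Each $\rho^{(v)}$ has distinct Hodge-Tate weights and has the form
\[
\rho^{(v)}=\bigoplus_i\rho_i\otimes(1\oplus\eps^{-1}\oplus\dots\oplus\eps^{1-d_i}),
\]
where $\rho_i$ comes from a polarizable regular algebraic cuspidal representation. If $q\neq\ell$, $G$ is split at $q$, and $\pi_q$ is a subquotient of a principal series, then $\rho$ matches $\pi_q$ up to semisimplification.
\end{lemma}

\begin{proof}
Restrict $\pi$ to $G_1$. By \cite{Shin} it has a parameter $\psi=\boxplus\pi_i[d_i]$, and \cite[Thm.~2.1.1]{BLGGT} provides the $\rho_i$. As the infinitesimal character is regular, no proper Levi subgroup contributes to the discrete part of the trace formula. Its stabilization expresses the trace on the $\psi$-part of the discrete spectrum by the stable linear forms attached to $\psi$ in \cite{Art,Mok}. By linear independence of characters, at a split place $\pi_q$ belongs to the local Arthur packet of $\psi$. Hence it has the extended cuspidal support of $\psi_q$ \cite{Moe}.
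\end{proof}

\begin{lemma}\label{galoisfamily}
Every system of Hecke eigenvalues in a family of Proposition \ref{family} has an associated pseudo-representation of $\Gamma$. At a Taylor-Wiles ultraprime, its semisimplification sends Frobenius to an element of $\hat M$ lifting $t$, and sends a generator of tame inertia to $\nu(1+s)$.
\end{lemma}

\begin{proof}
Include the $U$-operators and $\Delta_m$ in the Hecke algebra. By \cite[Thm.~4.3.1]{Sch15}, Poincar\'e duality and the Hochschild-Serre spectral sequence, the Hecke algebra of the cohomology with finite coefficients is a quotient of a Hecke algebra of holomorphic cusp forms of large weights, modulo a nilpotent ideal whose exponent depends only on $\dim X$. Apply Lemma \ref{galois} to these forms and pass to the limit.
\end{proof}

For a compatible system with distinct Hodge-Tate weights, neatness means that no component of the monodromy group permutes the weights of the identity component non-trivially while preserving a Borel pair. Equivalently, the monodromy group is the product of its center and its identity component. So the constituents of a neat representation stay irreducible on open subgroups. The following argument is adapted from Patrikis \cite{Pat}.

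\begin{lemma}\label{neat}
Given finitely many pure, regular, totally odd polarized compatible systems over a CM field $L$, there is a CM extension, Galois over $\Q$, over which each is a direct sum of neat systems attached to cuspidal representations.
\end{lemma}

\begin{proof}
By \cite[Thm.~2.1]{PT} it suffices to achieve neatness. Choose a Frobenius element in the identity component with distinct eigenvalues. By purity and \cite[Lem.~1.4]{PT}, there is a Galois CM field $M\supset L$ that contains these eigenvalues and over whose completions the system is defined. The identity components are split over these completions. We show that the system is neat over $M$.

By a theorem of Serre, all the monodromy groups become connected over one finite Galois extension $M'/\Q$ containing $M$. Given $\gamma\in\mathrm{Gal}(M'/M)$, choose a prime $\ell_0$ at which $\gamma$ is a Frobenius element. Then $\ell_0$ splits in $M$, so the identity component is split over $\Q_{\ell_0}$. Its dominant Hodge-Tate cocharacter is therefore fixed by $\gamma$. This cocharacter separates the weights, so $\gamma$ fixes every weight. Thus almost all Frobenius elements above $\gamma$ satisfy the condition for neatness, which does not depend on $\ell_0$.
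\end{proof}

\subsection{Statement and first reductions}
Let $\fp$ come from a representation $\pi$ as in Lemma \ref{galois}. Let $W\subset H^i_\fp$ be a pure Galois submodule on which the unramified Hecke operators act by scalars. Let $\sH$ be the Zariski closure of the image of $\rho\oplus\eps$, and let $\mathsf G_W$ be the Zariski closure of the image of $G_L$ in $\PGL(W)\times\sH$.

\begin{theorem}\label{structure}
The kernel $U$ of $\mathsf G_W\to\sH$ is unipotent. Let $V$ be an irreducible $\sH^0$-constituent of $U^{\mathrm{ab}}$. There are irreducible $\sH^0$-constituents $\rho',\rho''$ of $\rho\oplus1$ and a character $\chi$ of $\sH^0$ such that $\rho'\otimes\rho''^\vee\otimes\chi$ contains $V$ and has no Hodge-Tate weight $0$.
\end{theorem}

By Proposition \ref{ES}, the ratios of the eigenvalues of $g$ on $W$ are values at $\rho(g)$ of differences of weights of $V_\mu$. This is a closed condition, so $U$ is unipotent. If each $\rho^{(v)}(g)$ has distinct eigenvalues, then the corresponding fiber of $\hat T/\Omega_\mu\to\hat T/\Omega$ is reduced, and $g$ is semisimple on $W$. Hence a general element of $\mathsf G_W^0$ is semisimple, and its Cartan subgroups are tori. In particular \emph{$V$ has no zero weight}. This step follows \cite{Nek}.

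\subsubsection{}
The image of $G_L$ is open in its Zariski closure over $\Q_\ell$ \cite{Bog}. So we may choose $\phi\in G_L$ whose image is a general element of $(\sH\cap\ker\eps)^0$. We call its eigenspaces on the $\rho^{(v)}$ \emph{blocks}. The weights of a block $a$ form a string $\lambda,\lambda\eps^{-1},\dots,\lambda\eps^{1-d_i}$. Its Hodge-Tate weights at any given embedding form a segment, with midpoint $h_a$. For fixed $v$ these segments are disjoint, so the $h_a$ are distinct.

The centralizer of $\rho(\phi)$ in $\hat G_1$ is a Levi subgroup $\hat M$. Let $Z$ be its connected center, which acts on the block $a$ by a character $e_a$. In type $A$ the $e_a$ form a basis of $X^*(Z)$. In type $C$ duality pairs $a$ with a block $-a$, and the only relations are $e_{-a}=-e_a$; for each $v$ exactly one block is self-dual. A character of $Z$ is \emph{allowed} if it is a rational multiple of some $e_a-e_b$, with $a,b$ in the same $\rho^{(v)}$.

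\subsection{Enlarging the monodromy}
Let $\theta$ run over the $Z$-weights of $\End V_\mu$ that are zero or not allowed. Put $Z_\theta=(\ker\theta)^0$, so that $Z_0=Z$. Choose $\nu_\theta\in X_*(Z_\theta)\otimes\Z_\ell$ lying in no proper rational subspace. After scaling, $\nu_\theta$ defines a Taylor-Wiles datum with Frobenius $\phi$ whose character is trivial on $G_2$. The character of $G_2$ therefore does not vary in the family.

Take $(\dim H^*_\fp)^2+1$ data for each $\theta$. The differential of $C$ vanishes on a subscheme through $0$ defined by at most $(\dim H^*_\fp)^2$ equations. On an irreducible component through $0$, at most that many coordinates vanish identically. So there is a disc, mapping to this component with origin going to $0$, on which one coordinate of each kind $\theta$ is non-constant. Let $\phi_\theta$ and $\tau_\theta$ be Frobenius and tame inertia at the corresponding ultraprime.

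Over the disc, $\cW=H^i(C)$ is free, with fiber $H^i_\fp$ at the origin. After a finite base change and shrinking, its finitely many pseudo-representations come from representations on free modules. Let $\brho$ be the direct sum of these and $\eps$. Let $\bG$ be the Zariski closure of $\Gamma$ in $\PGL(\cW)\times\GL(\brho)$ over the function field. By Proposition \ref{ES}, the kernel of $\bG\to\GL(\brho)$ has unipotent identity component.

\subsubsection{}\label{tori}
By Lemma \ref{galoisfamily}, the semisimple part of $\tau_\theta$ generates a torus in $\bG$ isogenous to $Z_\theta$. We ignore this isogeny. We claim that the torus preserves the lattices $\cW$ and $\brho$ over the completed local ring $R=k[[z]]$ at the origin.

For general $e\in\Z_\ell$ it lies in the Zariski closure of the group generated by $g=\phi_\theta\tau_\theta^e$. It acts by $e_a$ on the summand of $\brho$ where $g$ reduces to its eigenvalue on the block $a$. Apply Proposition \ref{ES} to an ultraprime with Frobenius $g$. By Hensel's lemma, $\cW_R$ splits into summands indexed by the $\Omega_M$-orbits of weights $\lambda$ of $V_\mu$, and the torus acts on such a summand by $\lambda$. This proves the claim.

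In particular $\theta=0$ gives a copy of $Z$ in $\bG$. The torus generated by $\tau_\theta$ is conjugate to its subtorus $Z_\theta$. It suffices to check this in the image of $\bG$ in $\GL(\brho)$, whose closure over $R$ is smooth. Modulo $z$, both tori preserve a composition series and act in the same way on the graded pieces. So they are conjugate modulo $z$, and hence conjugate by smoothness.

\begin{lemma}\label{allowed}
All weights of $Z$ on $\Lie\bG$ are allowed.
\end{lemma}

\begin{proof}
We may treat each generic system of Hecke eigenvalues separately. The group $\bG$ is the closure of a finitely generated subgroup of $\Gamma$. So it is unchanged by specialization at a point outside a countable subset of the disc. We may thus assume that $\bG$ is the Zariski closure of a compact $\ell$-adic group $\Gamma_x$.

Let $\theta$ not be allowed. After conjugating $Z$, there is $\tau\in\Gamma_x\cap\bG^0$ whose semisimple part generates $Z_\theta\subset Z$. The reductive quotient of $\bG$ has allowed weights. So it suffices to show that $Z$ acts trivially on the centralizer $\fu$ of $Z_\theta$ in the Lie algebra of the unipotent radical. Note that the $e_a$ stay distinct on $Z_\theta$, for each $v$. Choose $Y\in\Lie Z$ separating the $Z$-weights of $V_\mu$.

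Let $N\in\fu$ with $\exp N\in\Gamma_x$. Choose $g_j\in\Gamma_x$ converging to $\tau\exp N$, such that the semisimple part of each $g_j$ generates a maximal torus of $\bG$. The Lie algebra of this torus contains a conjugate $Y_j$ of $Y$ whose image in the reductive quotient converges to that of $Y$. In terms of Proposition \ref{ES} for $g_j$, the element $Y_j$ acts by $\lambda(Y)$ on the summand indexed by $\Omega_M\lambda$. The actions in that proposition have bounded denominators, so a subsequence of them converges. The supports of the different summands stay apart in the limit, since the limiting Satake parameter has stabilizer in $\Omega_M$. Hence the idempotents converge, and so does $Y_j$. Its limit lies in $Y+\fu$ and commutes with $\tau\exp N$.

Comparing this with the case $N=0$ shows that $[Y,N]$ vanishes in the $\tau$-coinvariants of $\fu^{\mathrm{ab}}$. By Chevalley's theorem, $\Lie\Gamma_x$ contains the derived algebra of its algebraic hull over $\Q_\ell$. So the span of the elements $N$ above contains $[Y,\fu]$. On $\fu^{\mathrm{ab}}$ the element $\tau$ is unipotent and commutes with $Y$. It follows that $Y$ kills $\fu^{\mathrm{ab}}$, and hence $\fu$.
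\end{proof}

\subsection{Proof of Theorem \ref{structure}}
The closure of $\bG$ over $R$ is smooth. So the $Z$-weights on the Lie algebra of its special fiber are allowed. This fiber contains $Z$ and the Galois monodromy group of the fiber at the origin. The connected subgroup that they generate has reductive quotient $\sH^+=\langle\sH^0,Z\rangle\subset\GL(\rho\oplus\eps)$, up to isogeny. Therefore $V$ occurs in an irreducible $\sH^+$-module $V^+$ whose weights are differences of weights of $V_\mu$ and are allowed on $Z$.

The groups $\sH^0$ and $\sH^+$ have the same constituents on $\rho$. So the center of $\sH^0$ is central in $\sH^+$. It acts non-trivially on $V$, because $V$ has no zero weight. Hence $V^+$ has no zero weight.

A maximal torus of $\sH^+$ is generated by $Z$ and the central cocharacter given by Frobenius weights. The latter acts trivially on $V^+$, as $W$ is pure. So a weight $\sum n_ae_a$ of $V^+$ has Hodge-Tate weight $\sum n_ah_a$. This is non-zero for every non-zero allowed weight. Let $\theta$ now be the highest weight of $V^+$.

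Suppose that $\theta=e_a-e_b$; in type $C$ this includes $2e_a$ and $e_a$. Let $\rho',\rho''$ be constituents in which $e_a,e_b$ occur, taking the trivial representation if $e_b=0$. These weights are extremal. By \cite{Kum}, $V^+$ lies in a Tate twist of $\rho'\otimes\rho''^\vee$. All weights of that twist are allowed. They are non-zero, because its central character is that of $V^+$. The theorem follows in this case.

Otherwise either $\theta=j(e_a-e_b)$, with $j\geq2$ and $e_a,e_b$ independent, or $\theta=je_a$ with $j\geq3$. If $V^+$ is a character we take $\rho'=\rho''=1$. If not, let $\alpha$ be a root of $\sH^+$ with $\langle\theta,\alpha^\vee\rangle>0$. Then $\theta-\alpha$ is allowed, and $\alpha$ has the form $e_{a'}-e_{b'}$. By inspection, either $\alpha$ is proportional to $\theta$, or $\theta=2e_a-2e_b$ and $\alpha\in\{2e_a,-2e_b\}$.

Suppose that every such $\alpha$ is proportional to $\theta$. Then the weights of $V^+$ are $\theta,\theta-\alpha,\dots,-\theta$. Since $0$ does not occur, we are in type $C$, with $\alpha=2e_a$, $\theta=je_a$ and $j$ odd. So $V^+$ is a Tate twist of $\mathrm{Sym}^j\rho'$, where $\rho'$ is a two-dimensional constituent that is self-dual up to Tate twist. The $\rho_i$ of even weight are orthogonal \cite[Cor.~1.3]{BC11}, so $\rho'$ has odd weight. Then $V^+$ has odd weight, a contradiction.

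Finally suppose that $\theta=2e_a-2e_b$ and that $2e_a$ is a root. Then $2e_b$ is not a root, since $\theta$ is not in the root lattice. Hence $e_a\pm e_b$ are not roots either. Thus $\rho'$ has weights $\pm e_a$ and $V^+=\ad^0\rho'\otimes\chi$. We take $\rho''=\rho'$, as $\rho'\otimes\rho'^\vee\otimes\chi$ has the same set of weights as $V^+$. \qed

\section{A unitary Shimura variety}
\subsection{Preliminaries}\label{unitary}
In this section and the next, $\rho$ is $\rho_1$ or $\rho_1\oplus\rho_2$, as in Theorem \ref{selmer}. It is neat, of dimension $n\geq2$, with distinct Hodge-Tate weights. After a twist we may assume that $w=n-1$. Let $r_i$ be the irreducible constituents of $\rho$, and define $\bar\imath$ by $r_{\bar\imath}=r_i^{c\vee}\otimes\eps^{1-n}$. We call $r_i$ \emph{self-dual} if $\bar\imath=i$.

By neatness we may make a solvable CM base change, Galois over $\Q$. We may thus assume the following:
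\begin{itemize}
\item $F$ contains an imaginary quadratic field in which $\ell$ splits, and $\rho$ is semistable above $\ell$;
\item $d=[F^+:\Q]>2n^3+3$;
\item the automorphic representations descend to a CM subfield of index two in $F$, with non-trivial automorphism $\sigma$.
\end{itemize}

Let $G$ be the unitary group of the Hermitian space that is split at all finite places, has signature $(n-1,1)$ at two real places exchanged by $\sigma$, and is positive definite at the others. Its Shimura varieties $X_K$ are projective over $F$, of dimension $D=2n-2$. For their integral models we use the PEL covers of \cite{RSZ}. Put $\vs=\sigma c$. We normalize by a Tate twist, so that a form with Galois representation $\rho'$ is expected to contribute part of $\rho'\otimes(\rho'^\vs)^\vee$.

Write $W(\pi_f')$ for the multiplicity space of $\pi'_f$ in $H^D$. We use three facts.
\begin{enumerate}
\item Automorphic representations of $G$ with generic parameter have multiplicity one \cite{KMSW}.
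\item We have $W(\pi_f')^c\simeq W(\pi_f')^\vee$. Indeed, an antilinear isometry of the Hermitian space identifies the tower $(X_K)$ with its complex conjugate, and sends each local representation to its contragredient. Combine this with Poincar\'e duality.
\item Let $\pi_f$ be the generic member of the packet of $\rho$, and let $P_a$ be the generating function of the Hodge-Tate weights of $\rho_a$. Then $W(\pi_f)$ has generating function $\sum_aP_a^2$, up to the Tate twist.
\end{enumerate}
For (3), index the discrete series of $\mathrm U(n-1,1)$ by the Hodge-Tate weights of $\rho$. In the multiplicity formula of \cite{KMSW}, the characters of the definite places cancel in pairs. So a pair of discrete series occurs with $\pi_f$ exactly when its two weights belong to the same $\rho_a$.

\subsection{The special fiber}
Let $w\nmid\ell$ be a degree one prime of $F$, of norm $q$, away from the level. The special fiber of $X_K$ carries two one-dimensional $q$-divisible groups of height $n$. Dividing by their Frobenius kernels gives partial Frobenii with $F_1F_2=\Frob_w$. Let $\cP_1,\cP_2$ be the two Hecke polynomials of degree $n$. Let $h_w$ be the product of the $\gamma-q\gamma'$, over ordered pairs of roots of $\cP_1$ and of $\cP_2$.

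\begin{lemma}\label{vanish}
For any $\ell$-power torsion coefficient system coming from the level away from $q$, we have $\cP_1(F_1)=\cP_2(F_2)=0$ on $H^*(X_K)$. A power of $h_w$ depending only on $n$ kills $H^i(X_K)$ for $i\neq D$.
\end{lemma}

\begin{proof}
The Hecke correspondences are finite flat, and the Newton strata are smooth \cite{HT}. An identity between finite correspondences on a smooth variety can be checked on zero-cycles in a dense open subset.

Suppose that the first group has connected part of height $a$. A finite subgroup is determined by its \'etale part and the order of its connected part. So the Hecke algebra acts on zero-cycles through the twisted Satake homomorphism to $\GL_a\times\GL_{n-a}$, with $\GL_a$ acting by powers of $F_1$ through the valuation of the determinant. Hence $\cP_1(X)$ is divisible by $\prod_{0\leq j<a}(X-q^jF_1)$.

The case $a=1$ gives the first assertion. The cases $a\geq2$ show that $h_w$ kills the cohomology of each non-ordinary stratum. The ordinary locus is affine, so Artin vanishing and duality give the second assertion.
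\end{proof}

We fix a prime $w_0$ with $h_{w_0}(\rho)\neq0$, which is possible by purity.

\subsubsection{}\label{raising}
Now let $w$ be an ultraprime such that $q=\lim q_m$ is not a root of unity. Localize the limit cohomology at a maximal ideal of a commutative Hecke algebra. We assume that $h_{w_0}$ is non-zero there, and that the $n^2$ products of a root of $\cP_1$ and a root of $\cP_2$ are distinct. We also assume that $\cP_1$ has exactly one pair of roots with $\alpha=q\beta$. We adjoin the roots by an \'etale localization. A superscript $\gamma$ denotes the part where the eigenvalue of $\Frob_w$ has first factor $\gamma$.

Impose Iwahori level at the place of $F^+$ below $w$. The Bernstein presentation splits the cohomology into summands indexed by the orderings of the roots of $\cP_1$. Intertwining operators identify two summands whenever $\alpha$ and $\beta$ occur in the same order. So only two modules appear: the cohomology $\bH$ of hyperspecial level, and one other, $\bB$. Both lie in degree $D$. The Hecke maps $\bB\to\bH$ are the multiples of a single map $p$, and every composite of Hecke maps $\bH\to\bB\to\bH$ is divisible by $\alpha-q\beta$.

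\begin{proposition}\label{mazur}
The monodromy operator $N$ at $w$ gives an exact sequence
\[
\bB^\alpha\xrightarrow{\ N\ }\bB^\beta\xrightarrow{\ p\ }\bH^\beta\longrightarrow0,
\]
and $p(\bB^\alpha\cap\ker N)\subset(\alpha-q\beta)\bH$.
\end{proposition}

\begin{proof}
Let $X'\to X_K$ classify subgroups $C$ of order $q_m$ in the first $q_m$-divisible group $\mathscr G$. It is strictly semistable, with special fiber $Y_0\cup Y_1$. On $Y_0$ the subgroup is the Frobenius kernel. So $Y_0$ is the special fiber of $X_K$, and $Y_{01}=Y_0\cap Y_1$ is the divisor where $\mathscr G$ is not ordinary. Put $Y_i^\circ=Y_i\setminus Y_{01}$. The subgroup $C$ is \'etale exactly on $Y_1^\circ$. Nearby cycles give a triangle
\[
R\Gamma_c(Y_0^\circ)\to R\Gamma(X'_{\overline\Q})\to R\Gamma(Y_1^\circ).
\]

The Hecke algebra of $\GL_1\times\GL_{n-1}$ acts through its positive elements, and gives a factorization $\cP_1(X)=(X-U)\mathcal Q(X)$. Here $U$ sends $(\mathscr G,C)$ to the sum of the $(\mathscr G/C,C')$ such that $C'$ has cyclic preimage in $\mathscr G$. These correspondences send \'etale subgroups to \'etale subgroups, so they act on the triangle. If $\mathscr G$ is ordinary and $C$ is connected, then exactly one $C'$ is connected. Thus $U=F_1$ on the first term. On $Y_1^\circ$ the connected part belongs to the factor $\GL_{n-1}$, and the count in Lemma \ref{vanish} gives $\mathcal Q(F_1)=0$.

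The roots are distinct. Hence $R\Gamma_c(Y_0^\circ)^\beta$ maps isomorphically onto the part of $R\Gamma(X'_{\overline\Q})^\beta$ where $U=\beta$. The summand $U=\beta$ is a copy of $\bB$, since on a representation with a Steinberg factor $U$ acts by the smaller of the two linked roots. Therefore $R\Gamma_c(Y_0^\circ)^\beta=\bB^\beta[-D]$. We may take $p$ to be the trace map, which becomes the natural map to $H^D(Y_0)^\beta$. Dually, $R\Gamma(Y_0^\circ)^\alpha=\bB^\alpha[-D]$, and restriction from $Y_0$ is a Hecke map $\bH^\alpha\to\bB^\alpha$.

The excision sequence now places $H^*(Y_{01})^\beta$ in degrees $D-1$ and $D$. The Gysin sequence places it in degrees $D-2$ and $D-1$. So it lies in degree $D-1$, and we have exact sequences
\[
0\to\bH^\alpha\to\bB^\alpha\to H^{D-1}(Y_{01})^\beta(-1)\to0,\qquad
0\to H^{D-1}(Y_{01})^\beta\to\bB^\beta\to\bH^\beta\to0.
\]
By the Picard-Lefschetz formula \cite{RZ}, $N$ is the composite through $H^{D-1}(Y_{01})$, up to sign. Both assertions follow.
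\end{proof}

\subsection{Partial Galois actions}
Localize all cohomology at the residual representation of $\rho$. Fix a tame level, with set of bad primes $S$. Let $g_1,\dots,g_e$ topologically generate the largest quotient of $G_{F,S}$ that is an extension of the residual image by a pro-$\ell$ group. Define an element of the completed Hecke algebra by
\[
h=h_{w_0}\prod_i\mathrm{disc}(g_i^{n!}),
\]
where $\mathrm{disc}$ is the discriminant of the characteristic polynomial. The number $e$ is bounded in terms of $|S|$. By neatness, every element of $G_F$ is a product of two elements whose discriminants at $\rho$ have bounded valuation. So for $|S|$ bounded we can, and do, arrange that $h(\rho)$ has bounded valuation.

\begin{proposition}\label{partial}
The group $G_F\times G_F$ acts on $H^D(X_K,\cL_\xi)[1/h]$, commuting with the Hecke operators, and $g\in G_F$ acts as $(g,g^\vs)$. Moreover:
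\begin{enumerate}
\item This action satisfies every identity with Hecke coefficients that holds on all the $\rho'\boxtimes\rho'^\vee$ of this tame level, such as the Cayley-Hamilton identity. It is compatible with \S\ref{unitary}(2).
\item After multiplication by a power of $h$ depending only on $n$, it is defined on the cohomology with finite coefficients, functorially.
\item For each $j$, and for $w$ in a set of density one, $F_1$ and $(\Frob_w,1)$ agree modulo $\ell^j$ after the same multiplication.
\end{enumerate}
\end{proposition}

\begin{proof}
First take a weight $\xi'$ such that, at one embedding, the $2n$ Hodge-Tate weights of $\rho'\oplus\rho'^\vs$ satisfy no linear relation with coefficients of absolute value at most $4$, and such that all parameters are generic. By \S\ref{unitary}(1), $W'=W(\pi'_f)$ has distinct Hodge-Tate weights. By Lemma \ref{vanish}, its constituents on a small open subgroup have the form $r\otimes(r'^\vs)^\vee$, with $r,r'$ constituents of $\rho'$ on that subgroup.

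Purity of $\det r$ shows that $r$ and its conjugate dual have the same sum of Hodge-Tate weights. By the choice of $\xi'$ they are equal, and likewise for $r'$; compare \cite[Lem.~5.4.5]{BLGGT}. A self-dual, multiplicity free module with self-dual constituents is semisimple. So $W'$ is semisimple.

If $h(\pi')\neq0$, no $g_i$ permutes the weights, so $\rho'$ is neat. Lemma \ref{vanish} then shows that $W'$ is a sum of representations $r\otimes(r'^\vs)^\vee$ of the whole group $G_F$. This defines the action on $W'$. For a density one set of $w$ the $n^2$ eigenvalues are distinct, and then $F_1=(\Frob_w,1)$ by Lemma \ref{vanish}. Since $F_1$ is integral, so is $h\cdot(g,1)$ for every $g$. The second factor is treated in the same way.

Now let $\cL$ be a coefficient system killed by $\ell^j$. It embeds in a sum of copies of the direct image of $\cL_{\xi'}/\ell^j$ from a sufficiently small level $K'$. By Lemma \ref{vanish}, up to a bounded power of $h_{w_0}$, the group $H^D(X_K,\cL)$ embeds in a sum of copies of the reduction modulo $\ell^j$ of the lattice in $H^D(X_{K'},\cL_{\xi'})$. Define the action of $(g,1)$ by $F_1$, for $w$ in the density one set for $K'$ with $\Frob_w$ close to $g$. Independence of the choices, and all the identities, are inherited from the weight $\xi'$. Finally let $j\to\infty$.
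\end{proof}

\begin{lemma}\label{mult}
The semisimplification of $W(\pi_f)$ is $\bigoplus r_i\boxtimes r_j^\vee$, where $(i,j)$ runs over the pairs such that $r_i$ and $r_j$ lie in the same $\rho_a$.
\end{lemma}

\begin{proof}
The multiplicities of the joint eigenvalues of $(F_1,F_2)$ on $W(\pi_f)$ are independent of $\ell$, by the Lefschetz formula. Choose a prime $\ell_0$ at which the $\rho_a$ are irreducible \cite[Thm.~1.7]{PT}. By Proposition \ref{partial}(3), applied at both primes, it suffices to work at $\ell_0$. There the semisimplification is $\sum m_{ab}\,\rho_a\boxtimes\rho_b^\vee$, and $\sum m_{ab}P_aP_b=\sum P_a^2$ by \S\ref{unitary}(3). The functions $P_1^2,P_1P_2,P_2^2$ are linearly independent, so $m_{ab}=\delta_{ab}$.
\end{proof}

\subsubsection{}\label{algebras}
Consider levels $K_m$ that are Iwahori at $\ell$ and have boundedly many bad primes, in the weight $\xi$ of $\rho$. Let $\T_m$ be the integral Hecke algebra of $H^D(X_{K_m},\cL_\xi)[1/h]$, including the $U$-operators and $\Delta_m$ at Taylor-Wiles primes. Let $\cA_m$ be the image of $\T_m[G_F]$, acting through the first factor on this cohomology and also on the associated representations $\rho'$.

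These are Cayley-Hamilton algebras with boundedly many generators. So they are quotients of one algebra that is finite over a complete Noetherian ring \cite{WE}. Taking limits modulo each power of the radical defines $\T_\infty\subset\cA_\infty$. The ultraproduct of the $\cA_m$ acts on the limit cohomology with $h$ inverted. On a subquotient of finite length supported at points of $\T_\infty[1/\ell]$, it acts through $\cA_\infty$. Indeed, modulo a power of the ideal of those points, the kernel of the map to $\cA_\infty$ is generated by sequences of scalars tending to zero.

\begin{lemma}\label{semistable}
Every $\cA_\infty$-module of finite dimension over $k$ is admissible, and is semistable above $\ell$ with Hodge-Tate weights in a fixed interval.
\end{lemma}

\begin{proof}
A finite quotient of a stable lattice is an $\cA_m$-module for almost all $m$. By \cite{Liu} it therefore suffices to show that the first action on each $W'=W(\pi'_f)$ is semistable. Its constituents are constituents of $\rho'$, which is semistable \cite{Car14}. So it suffices to show that it is de Rham.

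Let $\mathsf G_1,\mathsf G_2$ be the monodromy groups of the two actions on $W'\oplus\rho'$. By the Cayley-Hamilton identity, general elements of their identity components are semisimple. So they have no non-trivial central unipotent elements. It follows that $\mathsf G_1\times\mathsf G_2$ acts faithfully on $W'\oplus\rho'\oplus\rho'$. Restricted along $g\mapsto(g,g^\vs)$, this representation is de Rham. Hence so is every representation of $\mathsf G_1\times\mathsf G_2$.
\end{proof}

\section{Vanishing of Selmer groups}
\subsection{A self-dual family}
By \cite{Bog} and purity, some $g_0\in G_F$ acts by a scalar on $\rho$, with $\eps(g_0)$ of infinite order. Put $b=2n^3+3$, and choose independent units $u_1,\dots,u_b$ of $F^+$. Their Kummer cocycles remain independent on $\ker(\rho\oplus\eps)$, because $g_0$ is central in the image and acts non-trivially on $k(1)$.

We can therefore choose $b$ Taylor-Wiles data with the following properties. Each changes the level at a single place of $F^+$, where $M$ is the diagonal torus and the entries of $\nu$ are linearly independent over $\Q$. The matrix $(\log_au_{a'})$ of limits of discrete logarithms at these ultraprimes is invertible.

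The complex of Proposition \ref{family} lies in degree $D$. Lift a Hecke idempotent at the bad places that projects onto one copy of $W(\pi_f)$. This gives a free $A$-module $\cW$ with an action of $\Gamma\times\Gamma$ and with fiber $W(\pi_f)$ at $0$.

The self-duality of \S\ref{unitary}(2) extends to $\cW$. At the bad places, rank one idempotents belonging to the same $\pi_f$ give isomorphic summands. At the Taylor-Wiles places the duality replaces the Borel subgroup by its opposite. This does not change Harish-Chandra induction, by a theorem of Howlett and Lehrer. The representative $t$ is also preserved, because it is determined by the pseudo-representation.

Choose an element of $\Gamma$ with distinct eigenvalues on $\rho$. By Lemma \ref{mult}, after shrinking, its two actions split $\cW$ into lines. So the Hecke algebra acts on each line by an $A$-valued character. Let $\chi_j$ be the character on the lines lifting $r_j\boxtimes r_j^\vee$. Its pseudo-representation is the trace of a representation $\brho_j$ on $A^n$, after shrinking \cite[Prop.~1.6.1]{BC09}.

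At any prime of $A$, the fiber of $\cW$ is multiplicity free. Its constituents have the form $r_I\boxtimes r_J^\vee$, where $I$ and $J$ are sets of indices and $r_I$ deforms $\bigoplus_{i\in I}r_i$.

\begin{lemma}\label{elliptic}
At every point $x\neq0$, all these $r_I$ are self-dual, and $\cW_x$ is semisimple.
\end{lemma}

\begin{proof}
The character $\det r_I/\prod_{i\in I}\det r_i$ is close to $1$ and is semistable with bounded weights. So it is unramified above $\ell$. Apply class field theory to a suitable power of the unit $u_{a'}$. We get
\[
\sum_a\big(\nu_a(I)-\nu_a(\bar I)\big)\log_a(u_{a'})\log(1+s_a(x))=0\qquad(1\leq a'\leq b).
\]
Here $\nu_a(I)$ is the sum of the entries of $\nu_a$ belonging to $I$. If $I\neq\bar I$, then none of the first factors vanishes, and $x=0$. Semisimplicity follows from self-duality and multiplicity one.
\end{proof}

\begin{lemma}\label{selfdual}
There is a free $A$-module $\bW=\bigoplus_I\bW_I$ with an action of $\Gamma$, whose fiber $W$ at $0$ has semisimplification $\rho$. Each $\bW_I$ has a perfect conjugate self-duality, and is generically an irreducible constituent of $\brho_j$ for $j\in I$.
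\end{lemma}

\begin{proof}
The generic constituents of $\cW$ of the form $r_I\boxtimes r_I^\vee$ give a partition of the indices. By Lemma \ref{elliptic} each defines a self-dual direct summand $\cW_I$. Let $\bW_I\subset\cW_I$ be an eigenspace for the second action of our chosen element.

Localize at a prime of height one. The residual constituents of $r_I$ there are distinct, and they are self-dual by Lemma \ref{elliptic}. Relative to a fixed stable lattice, the stable lattices in $r_I$ are described by integer vectors $(a_i)$ indexed by these constituents. Duality acts by $a_i\mapsto c_i-a_i$ for certain integers $c_i$. The lattice $\cW_I$ is similarly described by a matrix $(a_{ij})$. Its self-duality gives $2a_{ij}=c_i-c_j+c'$ for a constant $c'$. So each column is homothetic to its dual.

The module of homomorphisms from $\bW_I$ to its conjugate dual is reflexive of rank one, hence free. By the above, a generator is an isomorphism in codimension one, and so it is an isomorphism.
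\end{proof}

\subsubsection{}
Extend $\ad\bW=\End\bW$ to $F^+$. On $\End\bW_I$, complex conjugation acts by minus the adjoint. The remaining part is induced from the $\Hom(\bW_I,\bW_J)$. Define a Selmer complex $R\Gamma_f(\ad\bW)$ over $F^+$ by the following local conditions.
\begin{itemize}
\item At the fixed bad places prime to $\ell$ we impose no condition.
\item Above $\ell$ we take the de Rham cocycles.
\item At a Taylor-Wiles place, $\ad\bW$ is the sum of the diagonal matrices and a module with no cohomology. We take the unramified classes of the diagonal.
\end{itemize}

The Weil-Deligne representations of $W$ are pure \cite{Car12,Car14}. So, after shrinking, the local $H^2$ vanishes at the fixed places, and the semistable lifting rings are smooth along the family \cite{All}. The de Rham cocycles are their tangent vectors, and hence form a subbundle.

Thus $R\Gamma_f(\ad\bW)$ is a perfect complex in degrees $[0,2]$, compatible with specialization. At $0$ it is the Bloch-Kato complex. At a point $x$, its $H^2$ is dual to the Selmer group $H^1_f(\ad\bW_x(1))$ for the orthogonal conditions, and
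\begin{equation}\label{euler}
h^1-h^0-h^2=\sum_{v\mid\infty}\Big(\tbinom n2-\dim(\ad\bW)^{c_v}\Big)\leq0.
\end{equation}
Equality holds exactly when the pairing is symmetric at every real place.

\subsection{Ramified classes}
Call a point $x$ \emph{special} if $g_0$ and $g_0^\vs$ act by scalars on every $\brho_{j,x}$, and some coordinate $s_a(x)$ lies in $\Z_\ell\setminus\{0\}$.

\begin{proposition}\label{classes}
If $x$ is special, then $H^1_f(\ad\bW_x(1))=0$.
\end{proposition}

\begin{proof}
Fix $j$ and put $\rho_x=\brho_{j,x}^{\mathrm{ss}}$. Let $\tau$ generate tame inertia at the $a$-th Taylor-Wiles ultraprime. Its eigenvalues on $\rho_x$ are multiplicatively independent elements of $\Z_\ell^\times$, and it acts trivially on $\rho_x^\vs$. Consider elements
\[
g=g_0^{e}\,\tau^{e'}(\tau^\vs)^{e''},\qquad e,e',e''\in\Z_\ell\setminus\{0\}.
\]
Given two eigenlines of $\tau$, choose $e,e'$ so that the eigenvalues $\alpha,\beta$ of $g$ on them satisfy $\alpha/\beta=\eps(g)^{-1}$. For general $e''$, an ultraprime $w$ with Frobenius $g$ satisfies the hypotheses of \ref{raising} at the character $\chi_j(x)$. So does $\vs w$, with the two factors exchanged. We are free to multiply $g$ by any element of $\Gamma'=\ker(\rho_x\oplus\rho_x^\vs\oplus\eps)$.

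The module $\bH$ is the $\chi_j(x)$-part of $\cW_x$. It is semisimple, and $\alpha-q\beta$ kills it. The module $\bB$ is the same for $w$ and for $\vs w$. It carries monodromy operators $N_1$ and $N_2$, given by inertia at $w$ in the two factors of $\Gamma\times\Gamma$. Write $\bB^{\gamma\delta}$ for the part where Frobenius at $w$ has eigenvalue $\gamma$ in the first factor and $\delta^{-1}$ in the second. Proposition \ref{mazur} gives exact sequences
\[
\bB^{\alpha\bullet}\xrightarrow{N_1}\bB^{\beta\bullet}\xrightarrow{p}\bH^{\beta\bullet}\to0,\qquad
\bB^{\bullet\beta}\xrightarrow{N_2}\bB^{\bullet\alpha}\xrightarrow{p}\bH^{\bullet\alpha}\to0,
\]
and shows that $\ker N_2\subset\ker p$ on $\bB^{\bullet\beta}$. Put $\mathcal E=\bB^{\bullet\alpha}/N_2(\bB^{\bullet\beta}\cap\ker p)$. For the first action of $\Gamma$ we obtain an extension
\[
0\to p(\bB^{\bullet\beta})\to\mathcal E\to\bH^{\bullet\alpha}\to0.
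\]
The two sequences give
\[
N_1\bB^{\alpha\alpha}=\bB^{\beta\alpha}\cap\ker p=N_2\bB^{\beta\beta},\qquad p(\bB^{\beta\beta})=\bH^{\beta\beta}.
\]
Hence the monodromy of $\mathcal E$ maps $\bH^{\alpha\alpha}$ onto $\bH^{\beta\beta}$.

Take $\beta$ in the constituent containing $j$. Then $\bH^{\beta\beta}\neq0$, so $\bH^{\alpha\alpha}\neq0$ for every choice of $\alpha$. Thus all the $\chi_i(x)$ agree. By Lemmas \ref{elliptic} and \ref{selfdual}, $\bW_x=\rho_x=\bigoplus r_I$, with self-dual summands.

For any choice of $\alpha$ in $r_I$ and $\beta$ in $r_J$, a subquotient of $\mathcal E$ now gives a class
\[
\kappa\in H^1(F,\Hom(r_I,r_J))
\]
that is ramified at $w$. It is de Rham by Lemma \ref{semistable}. It satisfies the Taylor-Wiles conditions, because inertia there acts on each Frobenius eigenspace through $\Delta_m$, which acts by scalars. If $I\neq J$, the local cohomology at $cw$ vanishes. If $I=J$, then $\kappa$ is a first order deformation of $r_I$. The eigenvalues of its regular elements are roots of the characteristic polynomials over the Hecke algebra, and these are conjugate self-dual. So $\kappa$ descends to $F^+$. In both cases we get a class over $F^+$ that satisfies all the local conditions except at the place below $w$.

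Let $V$ be $\Hom(r_I,r_J)$ with $I\neq J$, or $\ad^0r_I$. The bound on discriminants in \S4.3 persists at $x$, so the $r_I$ are irreducible on open subgroups. The monodromy group contains a maximal torus of $\GL_n$, so it is $\prod\GL(r_I)$. Hence $V$ is irreducible.

Let $y$ be a non-zero class in the dual Selmer group of $V$. The element $g_0$ acts on $V^\vee(1)$ by a non-trivial scalar. So the restriction of $y$ to $\Gamma'$ is non-zero, and its values span $V^\vee(1)$. We can therefore choose $g$ so that $y$ has non-zero image in the line $V^\vee(1)/(g-1)$. Then the local pairing of $\kappa$ and $y$ is non-zero at $w$ and zero elsewhere. This contradicts global reciprocity.

The remaining summands of $\ad\bW_x$ are copies of the quadratic character of $F/F^+$. Its dual Selmer group is the minus part of $\cO_F^\times\otimes k$, which is zero.
\end{proof}

\begin{proposition}\label{acyclic}
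We have $H^1_f(F^+,\ad W)=0$, and the pairing on $W$ is symmetric.
\end{proposition}

\begin{proof}
Suppose that $R\Gamma_f(\ad\bW)$ is not acyclic at $0$. It has amplitude two, so by the intersection theorem its support has codimension at most two at $0$. The conditions on $g_0$ and $g_0^\vs$ are given by at most $2n^3$ equations, which vanish at $0$. Since $b=2n^3+3$, the support contains a curve through $0$ on which they hold. Some coordinate is non-constant on this curve, so it takes every small value. Thus the support contains a special point $x$.

At $x$ we have $h^2=0$ by Proposition \ref{classes}, and $h^0=0$ because the constituents are self-dual. By \eqref{euler} the complex is acyclic at $x$, a contradiction. So it is acyclic at $0$, and equality holds in \eqref{euler}.
\end{proof}

\subsection{Proof of Theorem \ref{selmer}}
\subsubsection{}
We first show that every constituent of $\rho_1$ is self-dual. After a Tate twist, its Hodge-Tate weights lie in $[0,w]$, with $w>\dim\rho_1$. Limit multiplicities on a definite unitary group \cite{Clo} and base change give a conjugate self-dual cuspidal representation, Steinberg at some place, with the complementary weights. Use it as $\rho_2$. By Lemma \ref{neat} we may enlarge $F$ so that it is neat. Then $\rho$ has weights $0,1,\dots,n-1$ at every embedding.

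Suppose that some constituent of $W$ is not self-dual. Self-dual simple submodules split off, so $W$ has a simple submodule $r$ that is not self-dual. It is isotropic; let $e$ be its dimension. Let $\fn'\subset\ad W$ be the nilradical of the stabilizer of $r\subset r^\perp$, and let $\fn=\Hom(W/r^\perp,r)$. Both are stable under $G_{F^+}$. For a submodule $V\subset\ad W$, Poitou-Tate duality and purity give
\[
\dim H^1_f(F^+,V)\geq\chi(V):=\dim D_{\mathrm{dR}}(V)/\mathrm{Fil}^0-\sum_{v\mid\infty}\dim V^{c_v}.
\]

We compute $\chi(\fn)+\chi(\fn')$. The first terms count, over all embeddings of $F$, the pairs consisting of a weight of $r$ and a larger weight of $W/r$. By purity of $\det r$, the weights of $r$ at two conjugate embeddings have total $e(n-1)$. The weights of $W$ are consecutive, so these two embeddings contribute
\[
2e(n-1)-e(n-1)-2\tbinom e2=e(n-e).
\]
The pairing is symmetric, so each real place contributes $2\binom e2+e(n-2e)=e(n-e-1)$. Hence $\chi(\fn)+\chi(\fn')=ed$, and one of the two Selmer groups has dimension at least $d/2>n^2$. The kernel of its map to $H^1_f(F^+,\ad W)$ has dimension at most $n^2$. This contradicts Proposition \ref{acyclic}.

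\subsubsection{}
Return to an arbitrary $\rho$ as in \S\ref{unitary}. All its constituents are self-dual, so $W$ is semisimple and equals $\rho$. Proposition \ref{acyclic} gives $H^1_f(F^+,\ad\rho)=0$. By Shapiro's lemma this group contains $H^1_f(F,\Hom(r_i,r_j))$ for $i\neq j$, and $H^1_f=H^1_g$ by purity. This proves part (2).

\subsubsection{}
For part (1), suppose that $\rho=\rho_1=r\oplus r'$ with both summands non-zero. Take a single Taylor-Wiles ultraprime with regular Frobenius. By class field theory there are a fixed integer $a\geq1$ and anticyclotomic characters $\theta_m\colon G_F\to\Delta_m$, ramified only at this place of $F^+$, equal on inertia to the $a$-th power of the tautological character. Let $\nu$ be $a$ on the eigenlines in $r$ and $0$ on the others.

The representation $\theta_mr\oplus r'$ defines an $\cO[\Delta_m]$-valued system of Hecke eigenvalues. Adjoin it to the representations in \ref{algebras}. We get $\T_m'\subset\T_m\times\cO[\Delta_m]$ and $\cA'_m$, to which Lemma \ref{semistable} still applies. Write $\T'_m=\cO[\Delta_m]\oplus J_m$, where $J_m$ is the kernel of the second projection.

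Complete $\T'_\infty[1/\ell]$ at $\rho$, and call the result $\widehat\T$. There are no de Rham extensions between distinct $r_i$, and $\Hom(r_i,r_j)$ has no local cohomology at the ultraprime. So the completion of $\cA'_\infty$ is a product of matrix algebras over $\widehat\T$, each giving a self-dual semistable deformation of one $r_i$. Modulo $s$ these deformations are unramified at the ultraprime. Hence they are trivial, as $H^1_f(F^+,\ad\rho)=0$. Thus $\widehat\T/(s)=k$, and $\widehat\T=k[[s]]$.

So there is $f\in\T'_\infty$, non-zero at $\rho$, that kills the limit of the $J_m$. Let $\mathfrak m$ denote the radical. For each $j$ and almost all $m$, we then have $fJ_m\subset\mathfrak m^{j+1}\cap J_m=\mathfrak m^jJ_m$. The $J_m$ have boundedly many generators. The determinant trick gives $f_m\in\T'_m$ that kill $J_m$ and converge to a power of $f$.

The element $f\cdot((1+s)^a-1)$ is not nilpotent on the free module $\cW$. So, for almost all $m$, there is an automorphic point of $\T_m$ at which $f_m\neq0$ and $(1+s)^a\neq1$. This point kills $J_m$. Its Galois representation is therefore $\theta r\oplus r'$, with $\theta\neq1$ of finite order.

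The compatible systems of $\rho$ and $\theta r\oplus r'$ agree on $\ker\theta$. At some prime $\ell_0$ the first is irreducible on every open subgroup, by \cite{PT} and neatness. So the two systems differ by a twist $\psi$ of finite order. At $\ell$ this says that $\theta r\oplus r'\simeq\psi r\oplus\psi r'$. Neatness forces $\theta=\psi=1$, a contradiction. \qed

\section{Proof of Main Theorem}
\subsection{Interior cohomology}
\begin{theorem}\label{interior}
If $(G,X)$ is of type $A$ or $C$, then the image $H^i_!$ of $H^i_c(\Sh_{K,\overline\Q},\cL_\xi)$ in $H^i(\Sh_{K,\overline\Q},\cL_\xi)$ is semisimple.
\end{theorem}

\begin{proof}
Each simple adjoint datum of type $A$ or $C$ is covered by a datum as in \S\ref{setup}, with simply connected derived group. In type $A$ take a PEL datum, and in type $C$ use \cite[2.3.10]{Del}. Over a number field, each component of $\Sh_K$ has a finite \'etale cover by a product of components for such data. The sheaves match up to twists by characters. So we may assume that $G$ is as in \S\ref{setup}.

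Interior cohomology is pure and is a subquotient of $L^2$-cohomology. It is therefore a direct sum of Hecke eigenspaces $W$ to which Theorem \ref{structure} applies. By Lemma \ref{neat} and Theorem \ref{selmer}(1), we may enlarge the CM field $L$ so that every irreducible constituent of $\rho$ is neat and cuspidal automorphic. Each is conjugate self-dual up to a power of $\eps$. The group $\sH$ is then the product of $\sH^0$ and its center.

Suppose that $U\neq1$, and let $V$ be an irreducible quotient of $U^{\mathrm{ab}}$. The quotient $V\rtimes\sH$ of $\mathsf G_W$ defines a non-split extension of the trivial representation by $V$. It is de Rham, since $W$ and $\rho$ are. So $H^1_g(L,V)\neq0$.

Take $\rho',\rho'',\chi$ as in Theorem \ref{structure}. Comparing central characters, $\chi$ extends to $\sH$ so that $V\subset\rho'\otimes\rho''^\vee\otimes\chi$ is $G_L$-equivariant. On the center of $\sH$, the character $\chi$ is a product of powers of $\eps$ and of central characters of constituents of $\rho$. Hence $\chi\chi^c$ is a power of $\eps$. As $V$ has weight zero, Theorem \ref{selmer}(2) applies to $\rho'\otimes\chi$ and $\rho''$. It gives $H^1_g(L,V)=0$, a contradiction. So $U=1$, and $W$ is semisimple.
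\end{proof}

\subsection{Passage to compactifications}
Let $\mathcal R$ be the abelian category of rational mixed Hodge structures $M$ equipped with a continuous action of an open subgroup of $G_\Q$ on $M\otimes\Q_\ell$. Call $M$ \emph{good} if each of its simple subquotients in $\mathcal R$ is a semisimple Galois representation. Good objects are stable under subquotients, extensions, duals and Tate twists. Call a variety over $\overline\Q$ good if its compactly supported cohomology is good. Finite quotients of good varieties, torus torsors over them, and varieties stratified by them are good.

The cohomology of a smooth projective variety has a polarization compatible with both structures, by the Lefschetz decomposition and the Hodge-Riemann relations. It is therefore semisimple in $\mathcal R$, as in Deligne's theory of absolute Hodge classes. So a good smooth projective variety has semisimple $\ell$-adic cohomology.

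\begin{proof}[Proof of Theorem \ref{toroidal}]
By \cite{Pin}, toroidal compactifications are stratified by finite quotients of mixed Shimura varieties. Rational boundary components of data of type $A$ or $C$ are again of type $A$ or $C$. So it suffices to show that every mixed Shimura variety $Y$ of this type is good. We induct on the dimension of its pure part $S$.

After shrinking the level, $Y$ is a torus torsor over an abelian scheme over $S$. So we may assume that $f\colon Y\to S$ is an abelian scheme. Choose a smooth projective toroidal compactification $\overline Y$. Its boundary strata have pure parts of smaller dimension, so the boundary is good. By excision and duality, the kernels of
\[
H^i_c(Y)\to H^i(\overline Y)\to H^i(Y)
\]
are good. The image of the composite is $\bigoplus_jH^{i-j}_!(S,R^jf_*\Q_\ell)$, where the splitting comes from multiplication by integers on $Y$. It is semisimple by Theorem \ref{interior}. Hence $H^i_c(Y)$ is good.
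\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
As in Theorem \ref{interior}, we may assume that $(G,X)$ is of Hodge type. A Tate twist of $\cL_\xi$ is then a direct summand of $R^jf_*k$, for a power $f\colon Y\to\Sh_K$ of the universal abelian scheme. A smooth projective toroidal compactification $\overline Y$ maps to $\Sh_K^{\min}$. By the decomposition theorem, a Tate twist of $IH^i(\Sh^{\min}_{K,\overline\Q},\cL_\xi)$ is a Galois subquotient of $H^{i+j}(\overline Y_{\overline\Q},k)$. It is semisimple by Theorem \ref{toroidal}.
\end{proof}

\end{document}
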